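\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[theorem]{Question}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Asymptotic Tur\'an Formulas with Rational and Irrational Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
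\maketitle

\begin{abstract}
Let $\ex(n,\cF)$ be the Tur\'an number of a finite family $\cF$ of graphs. Erd\H{o}s and Simonovits asked which exponents can appear in an asymptotic formula $\ex(n,\cF)\sim cn^\alpha$. We find an open interval $I\subset(1,2)$ such that, for every rational $\alpha\in I$ and for a dense set of irrational $\alpha\in I$, some finite family satisfies
\[
\ex(n,\cF)=(1+o(1))(n/2)^\alpha.
\]
We also obtain Tur\'an numbers whose exact order has a logarithmic factor, and a single graph whose Erd\H{o}s--Stone--Simonovits error term is $\Theta(n^\alpha)$ with $\alpha$ irrational. The main tool is an asymptotically exact transfer from extremal problems over finite fields to Tur\'an problems for graphs.
\end{abstract}

\section{Introduction}

We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of a graph $G$. The \emph{Tur\'an number} of a finite family $\cF$ is
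\[
\ex(n,\cF):=\max\{e(G): v(G)=n\text{ and no member of $\cF$ is a subgraph of $G$}\}.
\]
The Erd\H{o}s--Stone--Simonovits theorem gives an asymptotic formula for it unless $\cF$ has a bipartite member. In that degenerate case such formulas are rare. They are known for $C_4$~\cite{Brown,ERS}, for $K_{2,t}$~\cite{Fur1}, for $K_{3,3}$~\cite{Brown,Fur2}, and for families of cycles related to generalized polygons~\cite{KSV}. The exponents in these results are $6/5$, $4/3$, $3/2$ and $5/3$. See~\cite{FS} for a survey.

Erd\H{o}s and Simonovits~\cite{Erdos,ES} conjectured that every degenerate problem has a formula of this kind, and asked which exponents occur. For finite families, their questions on the exponent take the following form.

\begin{ques}\label{q:ES}
Consider the numbers $\alpha\in(1,2)$ such that $\ex(n,\cF)\sim cn^\alpha$ for some finite family $\cF$ and some $c>0$.
\begin{enumerate}[(a)]
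\item Is every rational number in $(1,2)$ among them?
\item Are they all rational?
\end{enumerate}
\end{ques}

If one asks only for $\Theta(n^\alpha)$, then (a) is settled. Bukh and Conlon~\cite{BC} realized every rational exponent by a finite family, and a proof for single graphs is presented by Conlon et al.~\cite{Conlon}. Hou and Yang~\cite{HY} proved the analogue for generalized Tur\'an numbers, and Hu, Liu and Wu~\cite{HLW} made the forbidden graph connected. These results rest on random algebraic constructions, which do not determine a leading coefficient. In fact, Kang, Wang and Zhao~\cite{KWZ} showed that a leading coefficient need not exist. In this paper, we answer (a) affirmatively on an interval and answer (b) negatively.

\begin{theorem}\label{thm:main}
There is a nonempty open interval $I\subset(1,3/2)$ with the following properties.
\begin{enumerate}[(i)]
\item For every rational $\alpha\in I$, some finite family $\cF$ has $\ex(n,\cF)=(1+o(1))(n/2)^\alpha$.
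\item The same holds for a dense set of irrational $\alpha\in I$, all of which lie in $\mathbb Q(\sqrt5)$.
\item For every rational $\alpha\in I$, some finite family $\cF$ has $\ex(n,\cF)=\Theta\bigl(n^\alpha(\log n)^{3/2-\alpha}\bigr)$.
\end{enumerate}
\end{theorem}

In the spirit of~\cite{HY}, a family can be compressed into one graph, here at the cost of a large chromatic number. Let $t_r(n)$ be the number of edges of the $r$-partite Tur\'an graph.

\begin{corollary}\label{cor:single}
There are a graph $F$ and an irrational $\alpha\in(1,2)$ with $\ex(n,F)=t_{\chi(F)-1}(n)+\Theta(n^\alpha)$.
\end{corollary}

Our extremal graphs are $q$-fold covers of the incidence graph of a projective plane. The points and lines carry distinct \emph{names} in $\F_q^s$, which obey a prescribed algebraic rule and are hidden in the gluing maps of the cover. We forbid all small graphs that occur in no such cover. A sum-product argument then recovers both the plane and the field $\F_q$ from any sufficiently dense graph that avoids them. Once the names can be read, the rule bounds the degrees.

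Section~\ref{sec:cover} states the transfer theorem and builds the covers. Section~\ref{sec:field} recovers a field from local information, and Section~\ref{sec:read} uses it to prove the upper bound. Section~\ref{sec:rules} designs the rules. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:single}, and Section~\ref{sec:end} discusses what remains open.

\section{Covering a projective plane}\label{sec:cover}

In this section, we state the transfer theorem, define its forbidden family and prove its lower bound.

A \emph{rule} $\cR$ of dimension $s$ is a finite list of conditions. Each condition is a Boolean combination of polynomial equations over $\mathbb Z$ in finitely many $s$-tuples $v_i$ and scalars $z_j$. A set $N\subseteq\F_q^s$ \emph{obeys} $\cR$ if no condition has a solution with all $v_i\in N$ and all $z_j\in\F_q$. Let $\nu(q)=\nu_\cR(q)$ be the largest size of such a set.

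\begin{theorem}\label{thm:transfer}
There is an integer $k\ge13$ such that, for every $s$, there are $\eps\in(0,1)$ and $p_0$ with the following property. Let
\[
h(x)=cx^\sigma(\log x)^j,\qquad c>0,\quad 2k-\eps<\sigma<2k,\quad j\in\{0,1\},
\]
and define the increasing function $\varphi$ by $\varphi(xh(x))=\sqrt{h(x)}$. Let $\cR$ be a rule of dimension $s$ with $\nu(q)\le h(q)$ for all prime powers $q$. Then there is a finite family $\cF\ni C_4$ of connected graphs such that
\begin{enumerate}[(i)]
\item $\ex(n,\cF)\le(1+o(1))\frac n2\varphi(\frac n2)$;
\item along any sequence of prime powers $q\to\infty$ of characteristic at least $p_0$ with $\nu(q)\sim h(q)$, there are bipartite $\cF$-free graphs with $(2+o(1))qh(q)$ vertices and $(1+o(1))qh(q)^{3/2}$ edges.
\end{enumerate}
\end{theorem}

The graphs in (ii) attain the bound in (i). For some $c'>0$, we have
\begin{equation}\label{eq:alpha}
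\varphi(x)\sim c'x^{\alpha-1}(\log x)^{j(3/2-\alpha)},\qquad\text{where}\quad\alpha:=\frac32-\frac1{2\sigma+2},
\end{equation}
and $\varphi(x)=x^{\alpha-1}$ when $h(x)=x^\sigma$. The constant $k$ will be a large multiple of $4$.

We first choose the polynomial that hides the names. Put $D:=4(s+4)$. Let $\Gamma_t$ be the incidence graph between $[t]^D$ and its axis-parallel lines, and put $\Gamma:=\Gamma_D$. A \emph{label} is an $(s+1)$-tuple of scalars. Its first $s$ entries are its \emph{name}, and its last entry is its \emph{key}. Let $\Pi$ be a polynomial in two labels. A vector $a=(a_{P\ell})_{P\ell\in E(\Gamma)}$ of nonzero scalars \emph{encodes} a labeling $u$ of $V(\Gamma)$ if
\[
a_{P\ell}=\lambda_P\lambda_\ell\,\Pi(u(P),u(\ell))\qquad\text{for all }P\ell\in E(\Gamma)
\]
for some nonzero scalars $\lambda_v$. We call $a$ \emph{legible} if it encodes exactly one labeling over the algebraic closure.

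\begin{lemma}\label{lem:poly}
There are $p_0$ and an integer polynomial $\Pi$ such that the following hold over every algebraically closed field of characteristic at least $p_0$.
\begin{enumerate}[(a)]
\item For any name $\xi$ and labels $u\ne u'$, the polynomials $\Pi((\xi,\cdot),u)$ and $\Pi((\xi,\cdot),u')$ are linearly independent.
\item For any assignment of names to $V(\Gamma)$, the vector $(\Pi(u(P),u(\ell)))_{P\ell}$ is legible for all choices of keys outside a hypersurface of degree $O_s(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m:=s\,v(\Gamma)+1$. In characteristic zero, let $\Pi$ have degree $2m\,e(\Gamma)$ and algebraically independent coefficients. Its values at any $2m\,e(\Gamma)$ distinct points are independent linear forms in the coefficients.

Suppose that $\Pi((\xi,\cdot),u)=c\,\Pi((\xi,\cdot),u')$ with $u\ne u'$. Evaluating at $3s+4$ integers gives $3s+4$ independent linear equations on the coefficients over $\mathbb Q(\xi,u,u',c)$. This field has transcendence degree at most $3s+3$, a contradiction. Thus (a) holds.

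Suppose next that, for some names, the bad choices of keys are Zariski dense. They form a constructible set, so generic keys are bad. Take $m$ labelings $u_1,\dots,u_m$ with these names, whose keys are jointly algebraically independent over the names and the coefficients. By (a), their vectors have no zero entry. Hence the vector of $u_i$ encodes some $u_i'\ne u_i$. Let $Z_i\ne\emptyset$ be the set where these labelings differ, and put $z:=\sum_i|Z_i|\ge m$. For every edge $e=P\ell$, we have
\begin{equation}\label{eq:encode}
\Pi(u_i(e))=\lambda_{i,P}\lambda_{i,\ell}\,\Pi(u_i'(e)).
\end{equation}
If $e$ misses $Z_i$, then $\lambda_{i,P}\lambda_{i,\ell}=1$. So one scalar determines $\lambda_i$ on each component of $\Gamma-Z_i$. A connected edge-transitive graph has connectivity equal to its minimum degree~\cite{Watkins}. Each component therefore sends at least $D$ edges to $Z_i$, and there are at most $|Z_i|$ components because $\Gamma$ is $D$-regular. Thus $(s+3)z$ further scalars determine all $u_i'$ and $\lambda_i$.

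At least $Dz/2$ equations \eqref{eq:encode} have $e$ meeting $Z_i$. Regard them as arcs $u_i(e)\to u_i'(e)$. These arcs have distinct tails and are not loops, so at least half of them form a forest. This gives $(s+4)z$ independent linear equations on the coefficients. Comparing transcendence degrees over the field generated by the keys gives
\[
(s+4)z\le s\,v(\Gamma)+(s+3)z,
\]
contrary to $z\ge m$. By quantifier elimination, the bad keys therefore lie in a hypersurface of bounded degree.

With this degree fixed, (a) and (b) are first-order properties of the coefficients. They hold generically, hence for some integer polynomial, and hence for that polynomial in all large characteristics.
\end{proof}

Take two finite fields, the \emph{base field} $\F_Q$ and the \emph{fiber field} $\F_q$. Give each point and line $w$ of $\PG(2,Q)$ a label $u(w)\in\F_q^{s+1}$, and give each flag $P\ell$ a scalar $b_{P\ell}\in\F_q$. The flag is \emph{present} if its \emph{slope} $a_{P\ell}:=\Pi(u(P),u(\ell))$ is nonzero. In that case put $g_{P\ell}(x):=a_{P\ell}x+b_{P\ell}$. The resulting \emph{cover} has vertices $(w,x)$ with $x\in\F_q$, and edges $(P,x)(\ell,g_{P\ell}(x))$ for present flags. We say that $(w,x)$ lies \emph{over} $w$ and has \emph{height} $x$. Distinct neighbors of a vertex lie over distinct elements, so the cover is $C_4$-free. The \emph{transport} along a walk of present flags is the corresponding composition of the maps $g_{P\ell}^{\pm1}$.

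We need two configurations. A \emph{ladder} has \emph{hubs} $u_1,u_2,u_3$ and \emph{anchors} $c_{ij}\in N(u_3)$, where $i\in[2]$ and $j\in[k/4]$. It consists of distinct $v_1,v_2\in N(u_1)$, distinct $w_1,\dots,w_{k/4}\in N(u_2)$, and vertices $z_{ij}$ other than the hubs, where $z_{ij}$ is adjacent to the three distinct vertices $v_i,w_j,c_{ij}$. This is a form of the Reidemeister configuration. A \emph{$t$-grid} is a projective image of the points $\sum_{i\le D}x_ih_i$ with $x_i\in X_i$, together with the lines through them in the directions $h_i$. Here the $h_i\in\F_Q^2$ are pairwise nonparallel, the sets $X_i\subseteq\F_Q$ have size $t$, and the points and lines must form a copy of $\Gamma_t$. Its \emph{subgrids} come from subsets of the $X_i$.

Given constants $T$ and $J$, we call a cover a \emph{model} if the following hold.
\begin{enumerate}[(M1)]
\item The points have distinct names, and their set of names obeys $\cR$. The same is true of the lines.
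\item For any hubs over three noncollinear points and any anchors, there are at most $T$ ladders.
\item For any lines $r_0,\dots,r_k$ and affine maps $\gamma_1,\dots,\gamma_k$, at most $T$ lines $\ell$ meet the $r_i$ in $k+1$ distinct points and give transport $\gamma_i$ from $r_0$ via $\ell$ to $r_i$ for every $i\ge1$.
\item Every $JD$-grid has a $D$-subgrid whose slope vector is legible.
\end{enumerate}

\begin{lemma}\label{lem:models}
For suitable $T$ and $J$, there are models of the sizes stated in Theorem~\ref{thm:transfer}(ii).
\end{lemma}

\begin{proof}
Let $Q$ be the largest prime with $Q^2+Q+1\le\nu(q)$. Then $Q^2\sim h(q)$ and $Q/q^k\le q^{-\delta}$ for a fixed $\delta>0$. Assign names as in (M1), and choose all keys and all $b_{P\ell}$ independently and uniformly. By Lemma~\ref{lem:poly}(a), a flag is absent with probability $O(1/q)$. So the cover has the required size with probability $1-o(1)$. We check that (M2)--(M4) also hold with probability $1-o(1)$. Take $T\gg T_1\gg1$.

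For (M2), place the hubs over the coordinate points. Then $z_{ij}$ lies over a point $(x_j:y_i:1)$ with $x_jy_i\ne0$, and the anchors fix all ratios $x_j/y_i$. Thus there are at most $Q$ candidates for the projection of a ladder. Each lifts in at most one way, and shares a point $(x_j:y_i:1)$ with $O(1)$ others. If (M2) fails, then $T_1$ candidates sharing no such point all lift. Each lift prescribes $b$ on the $k$ flags under the edges $z_{ij}w_j$ and $z_{ij}c_{ij}$, in terms of the other data. The failure probability is thus at most $q^{O_k(1)}(Q/q^k)^{T_1}=o(1)$.

For (M3), fix the keys of the lines. By Lemma~\ref{lem:poly}(a), the transport between two lines through a point $P$ has a prescribed value with probability $O(q^{-2})$. These events are independent for distinct points $P$. If (M3) fails, we can greedily find $T_1$ offending lines with one of two properties. Either all their intersections with the $r_i$ are distinct, or they share a point on one $r_i$ and all their other intersections are distinct. For each offending line $\ell$, the transport from $r_0$ to $\ell$ has at most $q^2$ values and determines the transports from all $r_i$ to $\ell$. The failure probability is therefore at most
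\[
q^{O_k(1)}\Bigl(O\bigl(Q^2q^2q^{-2k-2}\bigr)^{T_1}+O\bigl(Qq^2q^{-2k}\bigr)^{T_1}\Bigr)=o(1).
\]

For (M4), there are at most $Q^{8+2D+JD^2}$ grids. Split each $X_i$ into $J$ blocks of size $D$. The $J^{D-1}$ subgrids whose block indices sum to $0$ modulo $J$ are vertex-disjoint. By Lemma~\ref{lem:poly}(b), each fails independently with probability $O(1/q)$. It suffices to take $J^{D-1}>k(8+2D+JD^2)$.
\end{proof}

For a large constant $L$, let $\cF$ consist of all connected graphs on at most $L$ vertices that are subgraphs of no model. It contains $C_4$ and all odd cycles of length at most $L$. Lemma~\ref{lem:models} proves Theorem~\ref{thm:transfer}(ii).

\section{Recovering a field from local information}\label{sec:field}

Small pieces of an $\cF$-free graph embed in models, but different pieces may use unrelated fields. In this section, we show how to extract one finite field from them.

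Let $G$ be $\cF$-free. Fix $o\in V(G)$, and consider only vertices within distance $\rho:=\lceil1/\eps\rceil+20$ of $o$. They induce a bipartite graph. Any bounded set of them, together with paths to $o$, embeds in a model. Moreover, one side can always be placed over the points: if each choice of side failed for some set, then the union of these two sets and their paths would not embed at all. Call the vertices on that side \emph{point-vertices}, and the others \emph{line-vertices}. A \emph{realization} of a set $W$ is an embedding of $G[W]$ in a model that places point-vertices over points and line-vertices over lines.

A \emph{term} is a scalar or an affine map computed from a realization of a bounded set. A statement is \emph{forced} if it holds in every realization of some bounded \emph{witness} set. Each argument below gives a bound on its witnesses that depends only on the data of Theorem~\ref{thm:transfer}. We fix these bounds in order of appearance and choose $L$ last. Thus, whenever we combine a bounded number of forced statements, they hold together in some realization. In particular, they cannot contradict one another.

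A \emph{forced field} is a finite field $\F$ with a term for each element, such that every entry of the addition and multiplication tables is forced, and distinct elements are forced to differ. A Boolean combination of integer polynomial equations of bounded size then holds for elements of $\F$ if and only if it is forced for their terms.

The next lemma adapts known sum-product arguments to this setting. Treating rich lines as affine maps is due to Elekes~\cite{Elekes}. The control of long words follows Tao~\cite{Tao}, and the use of quotients of differences follows Bourgain, Katz and Tao~\cite{BKT}.

\begin{lemma}\label{lem:field}
There is an absolute constant $c_0$ such that the following holds for $K\ge2$ and $M\ge K^{c_0}$. Let $X,Y$ be sets of at most $M$ scalar terms, and let $\cL$ be a set of at least $M^2/K$ invertible affine terms. Assume that
\begin{enumerate}[(i)]
\item within each of $X$, $Y$ and $\cL$, distinct members are forced to differ;
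\item for every $g\in\cL$, the equation $g(x)=y$ is forced for at least $M/K$ pairs $(x,y)\in X\times Y$.
\end{enumerate}
Then there are a forced field $\F$ with $M/K^{c_0}\le|\F|\le K^{c_0}M$, invertible affine terms $\psi_1,\psi_2$, and a set $\cH\subseteq\cL$ of size at least $M^2/K^{c_0}$, such that each $\psi_2^{-1}g\psi_1$ with $g\in\cH$ is forced to equal an element of $\Aff(\F)$.
\end{lemma}

\begin{proof}
We use $\lesssim$ and $\gtrsim$ to hide factors $K^{O(1)}$. A \emph{class} is a set of terms that are forced to be equal. We use the following principle.
\begin{itemize}
\item[$(*)$] Suppose that each term $w$ in a family has a set $\Omega(w)\subseteq\Omega$ of size at least $|\Omega|/R$, and that $\Omega(w)\cap\Omega(w')\ne\emptyset$ forces $w=w'$. Then the family splits into at most $R$ classes.
\end{itemize}
To see this, take a maximal collection of disjoint sets $\Omega(w)$. Note also that $|\cL|\lesssim M^2$, because two members share at most one pair in (ii).

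\emph{Step 1: Popular quotients.} Let $\cA\subseteq\cL$ have size $\gtrsim M^2$. For $g,h\in\cA$, let $E(gh^{-1})$ consist of the pairs $(h(x),g(x))\in Y^2$ supplied by (ii). By Cauchy--Schwarz, these sets have total size $\gtrsim M^5$. So $\gtrsim M^4$ of them have size $\gtrsim M$. Among these, take a maximal collection with pairwise intersections of size at most one. It has $\lesssim M^2$ members, which we call representatives. Two points determine an affine map, so each of the $\gtrsim M^4$ quotients is forced to equal a representative. Within a class, either of $g,h$ determines the other. After discarding small classes, we are left with $\gtrsim M^2$ classes, each containing $\gtrsim M^2$ quotients. The same argument applies to $g^{-1}h$.

\emph{Step 2: Long words.} Apply Step 1 to the quotients $g^{-1}h$ from $\cL$. The retained pairs form a bipartite graph of density $\gtrsim1$. We use the standard path lemma~\cite[Corollary 6.20]{TV}: a bipartite graph of density $\delta\le1/2$ with sides of size $N$ has subsets of its sides, each of size at least $\delta^{O(1)}N$, between which every pair is joined by at least $\delta^{O(1)}N^2$ walks of length three. It gives $\cA\subseteq\cL$ of size $\gtrsim M^2$ in which any $g,h$ are joined by $\gtrsim M^{10}$ walks of length six. Given $g$, such a walk is determined by its six classes, and these force the value of $g^{-1}h$. By $(*)$, the terms $g^{-1}h$ with $g,h\in\cA$ split into $\lesssim M^2$ classes.

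Now apply Step 1 to the quotients $gh^{-1}$ from $\cA$, and let $S$ be the set of retained representatives. A \emph{word} is a product of members of $S$ and their inverses. Each letter of a word $w$ of length $r$ can be written as $g_ih_i^{-1}$ in $\gtrsim M^2$ ways. For fixed $g_0\in\cA$,
\[
g_0^{-1}wg_0=(g_0^{-1}g_1)(h_1^{-1}g_2)\cdots(h_r^{-1}g_0).
\]
Given $w$, the $r+1$ classes on the right determine $g_1,h_1,g_2,\dots$ in turn. By $(*)$, the words of any fixed bounded length split into $\lesssim M^2$ classes.

\emph{Step 3: Translations.} By averaging, there are distinct $y_0,y_1\in Y$ that occur as first entries in $E(s)$ for $\gtrsim M^2$ members $s\in S$. These members have distinct pairs $(s(y_0),s(y_1))$. Hence a set $S_1$ of $\gtrsim M$ of them agree at $y_0$, and another member $s_2$ has a different value there. Fix $s_1\in S_1$, and take $y_0$ as the origin. The words in $\cT:=s_1^{-1}S_1$ are dilations whose slopes are forced to differ, and $M\lesssim|\cT|\le M$. We identify them with their slopes.

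Call a word a \emph{translation word} if it is forced to be a translation, and identify it with its value at $0$. For a translation word $u$, the words $u\circ t$ with $t\in\cT$ lie in distinct classes, each of which forces the value of $u$. By $(*)$, the translation words of bounded length split into $\lesssim M$ classes.

Fix $t_*\in\cT\setminus\{1\}$. For every word $w$, the commutator $wt_*w^{-1}t_*^{-1}$ is the translation by $(1-t_*)w(0)$. Taking $w=s_1^{-1}s_2$ gives a translation word $u_0$ that is forced to be nonzero. Conjugation by a word multiplies a translation by the slope of that word. Hence $fu_0$ is a translation word of bounded length whenever $f$ is an integer polynomial of bounded size in members of $\cT$.

\emph{Step 4: The field.} Let $u,u'$ be translation words of bounded length, with $u'\ne0$ forced. The $|\cT|^2$ translations $tu'+t'u$ lie in $\lesssim M$ classes. Thus $(t_1-t_2)u'=(t_3-t_4)u$ is forced for $\gtrsim M^3$ quadruples in $\cT^4$. If $t_3=t_4$, then $t_1=t_2$, and this accounts for at most $M^2$ quadruples. Therefore
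\begin{equation}\label{eq:quotient}
\frac u{u'}=\frac{t_1-t_2}{t_3-t_4}\quad\text{is forced for $\gtrsim M^3$ quadruples with $t_3\ne t_4$.}
\end{equation}
Consider all quotients $(t_1-t_2)/(t_3-t_4)$ with $t_3\ne t_4$. Each is forced to be zero or forced to be nonzero, according to whether $t_1=t_2$. The sum, difference or product of two quotients, or the inverse of a nonzero one, has the form $fu_0/(f'u_0)$. By \eqref{eq:quotient}, it is forced to equal a quotient. In particular, any two quotients are forced to be equal or forced to differ, with a fixed bound on the witness. Since forced statements are consistent, forced equality is an equivalence relation, and its classes form a forced field $\F$. Clearly $|\F|\ge|\cT|$. Each class contains $\gtrsim M^3$ quadruples by \eqref{eq:quotient}, so $|\F|\lesssim M$.

For $s\in S$, apply \eqref{eq:quotient} to $su_0s^{-1}$, to the commutator of $s$ and $t_*$, and to $(1-t_*)u_0$. It follows that the slope of $s$ and $s(0)/u_0$ lie in $\F$. In the original coordinate, put $\psi_2(x):=y_0+u_0x$. Then $\psi_2^{-1}s\psi_2\in\Aff(\F)$. Finally, choose $h\in\cA$ that occurs in $\gtrsim M^2$ retained quotients $gh^{-1}$. Let $\cH$ be the set of these $g$, and put $\psi_1:=h^{-1}\psi_2$.
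\end{proof}

\section{Reading the names from an $\cF$-free graph}\label{sec:read}

In this section, we prove Theorem~\ref{thm:transfer}(i). For a vertex $v$ of $G$, let $n_v$ be the number of vertices at odd distance at most $2\rho$ from $v$. The main step is a local degree bound.

\begin{prop}\label{prop:local}
Fix $C\ge1$ and $\eta>0$, and let $n$ be sufficiently large. Let $G$ be an $\cF$-free graph on at most $n$ vertices, and let $U$ be one side of a nonempty bipartite subgraph $G'$. Suppose that all degrees in $G$ and in $G'$ lie in $[d,Cd]$, where $d\ge\varphi(n)/C$. Then some $v\in U$ has $d_G(v)\le(1+\eta)\varphi(n_v)$.
\end{prop}

We use a standard variance bound, and its dual. Suppose that the points of $\PG(2,Q)$ have weights in $[0,A]$ with total at most $W$. The mean weight of a line is at most $W/Q$. Since two points lie on exactly one line, the squared deviations from this mean sum to at most $QAW$. Hence
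\begin{equation}\label{eq:variance}
\text{at most $Q^3A/(\eta^2W)$ lines have weight greater than $(1+\eta)W/Q$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Take $o\in V(G')$, and put $K:=d^\eps$ and $M:=n/d^2$. By \eqref{eq:alpha}, we have $M\le Kd^{1/k}\le d^{2/k}$. In this proof, $\lesssim$, $\gtrsim$ and $\approx$ hide factors $K^{O(1)}$ whose exponents depend only on $k$ and $s$. We choose $\eps$ small in terms of these exponents. No witness bound will depend on $C$ or $\eta$.

\begin{claim}\label{clm:plane}
There are a forced field $\F_Q$ with $Q\le d^{1.1}$, a projective frame, and a subgraph $G_1\subseteq G'$ of minimum degree $\gtrsim d$ with the following property. Every vertex of $G_1$ is forced to lie over a specified element of $\PG(2,Q)$ in this frame, called its \emph{position}.
\end{claim}

\begin{proof}
There are at least $d(d-1)$ point-vertices $z$ within distance three of $o$ in $G'$. Each is the middle of $\Omega(d^4)$ paths $uxzyv$. So some $u,v$ are joined by $d^{2-O(1/k)}$ such paths. Let $X$ and $Y$ be the sets of vertices $x$ and $y$ on them. As $G$ is $C_4$-free, either of $z$ and $(x,y)$ determines the path.

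In a realization, send the points under $u$ and $v$ to the points at infinity of two axes. The members of $X$ and $Y$ become distinct vertical and horizontal affine lines, which we regard as scalar terms. Any further neighbor $g$ of $z$ lies over the graph of an invertible affine map with $g(x)=y$. By averaging, $d^{2-O(1/k)}$ vertices $g$ have $d^{1-O(1/k)}$ such pairs each. Averaging again, we may assume that they all have pairs starting at the same two members of $X$. Two of them cannot share both pairs, so their maps are forced to differ.

For large $k$, Lemma~\ref{lem:field} now gives $\F_Q$ and a set $S_0$ of at least $n/\sqrt d$ vertices with positions. Let $S_{i+1}$ be the set of vertices with at least two $G'$-neighbors in $S_i$. These vertices acquire positions by taking meets or joins. For bounded $i$, induction gives $e_{G'}(S_i,S_{i+1})\ge d|S_i|-n\ge d|S_i|/2$ and $|S_{i+1}|\ge|S_i|/(2C)$. Some $i\le1/\eps$ has $|S_{i+1}|\le K|S_i|$. The graph between these two sets contains the required $G_1$.
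\end{proof}

Adjacent vertices with positions have incident positions, and distinct neighbors of a vertex have distinct positions. Therefore all paths of length two that start at a given position have distinct ends. This also holds for paths through vertices without positions, as one sees by realizing two of them. Consequently,
\begin{equation}\label{eq:fiber}
\text{at most $n/(d(d-1))\le2M$ vertices have any given position.}
\end{equation}

\begin{claim}\label{clm:sizes}
We have $Q\approx d$, $M\approx Q^{1/k}$ and $v(G_1)\approx n$.
\end{claim}

\begin{proof}
Put $n_1:=v(G_1)\gtrsim d^2$ and $m:=k/4$. Call a line \emph{heavy} if more than $2n_1/Q$ point-vertices of $G_1$ have positions on it. By \eqref{eq:variance} and \eqref{eq:fiber}, at most $d^{3/2}$ lines are heavy.

Choose a point-vertex $z$ of $G_1$ and three paths of length two from $z$, with distinct middle vertices and ends $u_1,u_2,u_3$. Discard the choices for which the ends have collinear positions or the line $u_2u_3$ is heavy. For fixed middle vertices, distinct pairs $(u_2,u_3)$ give distinct lines, and each pair allows at most one collinear $u_1$. So $\gtrsim n_1d^6$ choices remain.

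For fixed hubs $u_1,u_2,u_3$, these choices form a bipartite graph between $N(u_1)$ and $N(u_2)$. Averaged over all $n_1^3$ triples, it has $\gtrsim d^2(d^2/n_1)^2$ edges. A copy of $K_{2,m}$ in it gives a ladder. By convexity, the number of ladders obtained is
\[
\gtrsim n_1^3d^{m+2}(d^2/n_1)^{k}.
\]

We next count their possible hubs and anchors. There are $O(n_1^2d^{m+2})$ choices of $u_1,u_3$ and $c_{11},\dots,c_{1m},c_{21},c_{22}$. On the pencil at $u_3$, use a coordinate in which the line $u_3u_1$ is $\infty$, and let $\tau$ be the coordinate of $u_3u_2$. As in the proof of Lemma~\ref{lem:models}, we may write $c_{ij}-\tau=x_j/y_i$. Thus
\[
(c_{11}-\tau)(c_{2j}-\tau)=(c_{1j}-\tau)(c_{21}-\tau).
\]
For $j=2$, this equation has degree at most one in $\tau$. It is not an identity, because $c_{11}\notin\{c_{12},c_{21}\}$. So it determines $\tau$, and the other equations determine the remaining anchors. Since the line $u_2u_3$ is not heavy, there are at most $2n_1/Q$ choices of $u_2$.

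By (M2), each choice of hubs and anchors has at most $T$ ladders. Comparing the two counts gives $Q\lesssim(n_1/d^2)^k\le M^k\lesssim d$. On the other hand, $d\lesssim Q$, since degrees in $G_1$ are at most $Q+1$.
\end{proof}

\begin{claim}\label{clm:collision}
For each ordered pair $(\ell,\ell')$ of lines of $\PG(2,Q)$, color some of the lines $r\ne\ell,\ell'$. Suppose that the four flags on each resulting walk from $\ell$ via $r$ to $\ell'$ are positions of edges, and that equal colors force equal transports. If $m_1,m_2,\dots$ are the sizes of the color classes of all pairs, then $\sum m_i^2=O(Q^{8-2/k})$.
\end{claim}

\begin{proof}
We have $\sum m_i=O(Q^6)$, so the classes smaller than $2k(Q+1)$ contribute $O(Q^7)$. Discard them. A remaining class contains at least $(m_i/2)^{k+1}$ tuples $(r_0,\dots,r_k)$ that meet $\ell'$ in distinct points. For such a tuple, the transport from $r_0$ to $r_j$ via $\ell'$ is forced to equal the one via $\ell$. By (M3), each choice of $\ell,r_0,\dots,r_k$ allows at most $T$ lines $\ell'$. Hence $\sum m_i^{k+1}=O(Q^{2k+4})$. Now use H\"older's inequality $\sum m_i^2\le(\sum m_i)^{1-1/k}(\sum m_i^{k+1})^{1/k}$.
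\end{proof}

We now recover the fiber field. The graph $G_1$ has $\gtrsim Q^6M$ paths of length four that start at line-vertices. By \eqref{eq:fiber}, there are $\gtrsim Q^6$ triples $(\ell,r,\ell')$ that each carry $\gtrsim M$ of these paths. For each $(\ell,\ell')$, choose two vertices at position $\ell$ that both start paths over as many of these triples as possible. Color each corresponding $r$ by the ordered pair of ends of the two paths. In total, $\gtrsim Q^6$ triples are colored. Equal colors force equal transports, and different colors force different transports. By Claim~\ref{clm:collision} and Cauchy--Schwarz, some $(\ell,\ell')$ has $\gtrsim Q^{2/k}\approx M^2$ colors.

Apply Lemma~\ref{lem:field} to the heights of the vertices of $G_1$ at $\ell$ and $\ell'$, with one transport of each color. We obtain a forced field $\F_q$ with $q\approx M$.

A \emph{cluster} is a set $B$ of vertices with a common position, together with an injection $c:B\to\F_q$ and an invertible affine term $\psi_B$, such that each $x\in B$ is forced to have height $\psi_B(c(x))$. In the last application of Lemma~\ref{lem:field}, a pair $(x,y)$ lying on two members of $\cH$ has $\psi_2^{-1}(y)\in\F_q$. These pairs account for all but $O(M^2)$ of the $\gtrsim M|\cH|$ incidences, and each $y$ is in at most $|\cH|$ incidences. So $G_1$ contains a cluster of size $\gtrsim M$.

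The neighbors of a cluster at one position are matched to a subset of it, and form a cluster by transport. Taking one such step if necessary, we get a cluster of size $\gtrsim M$ in $U\cap V(G_1)$. It starts $\gtrsim MQ^2$ paths of length two in $G_1$, all with distinct ends. The ends at any one position form a cluster. By \eqref{eq:fiber}, we obtain clusters $B_w\subseteq U$ of size $\gtrsim M$ at $\gtrsim Q^2$ distinct positions $w$. Put
\[
S:=\bigcup_wB_w,\qquad e_S:=\sum_{v\in S}d_G(v)\approx Q^3M.
\]

Let $S^+$ be the set of vertices with at least two $G$-neighbors in $S$. These vertices have positions, and they receive all but at most $n$ of the edges from $S$. A \emph{piece} is the set of neighbors of some $B_w$ in $S^+$ at one position. Choose $\mu\approx M$ with $Q^3\mu\le e_S/K$. While some piece has at least $\mu$ uncovered vertices, cover those vertices by a new cluster. The new clusters are disjoint, and each position has $\lesssim1$ of them.

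A \emph{link} is a pair consisting of some $B_w$ and a new cluster that are joined by at least two edges. All but $o(e_S)$ edges from $S$ lie in links. Suppose that a link joins $B$ at a point $P$ to $B'$ at a line $\ell$. Two of its edges force
\begin{equation}\label{eq:link}
\psi_{B'}^{-1}g_{P\ell}\psi_B=\gamma_{P\ell}\quad\text{for some }\gamma_{P\ell}\in\Aff(\F_q).
\end{equation}
Then every edge $xy$ with $x\in B$ and $y\in B'$ has $c(y)=\gamma_{P\ell}(c(x))$.

Any set of links carrying at least $\eta e_S$ edges has $\gtrsim Q^3$ members. If we keep one random new cluster at each position, then $\gtrsim Q^3$ of these links survive for some choice. We call the survivors a \emph{section}. A section is a set of flags of $\PG(2,Q)$, with one cluster at each position and a map \eqref{eq:link} on each flag.

\begin{claim}\label{clm:crowded}
Fewer than $\eta e_S$ edges lie in links with $e(B,B')>(1+\eta)|B||B'|/q$.
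\end{claim}

\begin{proof}
Otherwise, take a section of such links. The group $\Aff(\F_q)$ acts orthogonally on the real functions on $\F_q$ with mean zero. The trace of the identity is $q-1$. Every other trace is at most zero, since a nonidentity affine map has at most one fixed point.

Let $\mathsf A$ be the block matrix, with rows indexed by lines and columns by points, whose block at a flag of the section is the action of $\gamma_{P\ell}$. Its other blocks are zero. Assign to each cluster $B$ the function $f_B:=1_{c(B)}-|B|/q$. Each link of the section has
\[
\langle\gamma_{P\ell}f_B,f_{B'}\rangle\ge e(B,B')-|B||B'|/q\gtrsim M.
\]
Since $\sum\|f_B\|^2\lesssim Q^2M$, we get $\|\mathsf A\|\gtrsim Q$. The diagonal blocks of $\mathsf A\mathsf A^*$ have norm at most $Q+1$. Removing them leaves a symmetric matrix $\mathsf N$ with $\operatorname{tr}\mathsf N^4\gtrsim Q^8$.

Color each walk from $\ell$ via $r$ to $\ell'$ in the section by the composition of its maps $\gamma^{\pm1}$. The trace of $\mathsf N^4$ is a sum over pairs of such walks with the same ends. Only pairs of equal color contribute positively. Claim~\ref{clm:collision} gives $\operatorname{tr}\mathsf N^4=O(qQ^{8-2/k})\lesssim Q^{8-1/k}$, a contradiction.
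\end{proof}

Call a position \emph{readable} if its name is forced to equal a tuple in $\F_q^s$, with the witness bound obtained in the next proof.

\begin{claim}\label{clm:readable}
Fewer than $\eta e_S$ edges lie in links whose new cluster has an unreadable position.
\end{claim}

\begin{proof}
Otherwise, take a section $\cB$ of such links. By convexity, there are pairwise nonparallel $h_1,\dots,h_D\in\F_Q^2$ and a set $Z$ of $\gtrsim Q^2$ affine points whose flags in all these directions lie in $\cB$. The preimage of $Z$ under $x\mapsto\sum x_ih_i$ has density $\gtrsim1$ in $\F_Q^D$. Apply Jensen's inequality in each coordinate. A proportion $\gtrsim1$ of all choices of $JD$ values per coordinate give a box inside this preimage. A coincidence between two of the resulting points or lines is a nontrivial linear equation in these values, so coincidences occur in a proportion $O(1/Q)$. Hence $\cB$ contains a $JD$-grid.

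Its image in a realization is again a grid. By (M4), some $D$-subgrid has a legible slope vector in that realization. Let $a^*$ be the vector of slopes of the maps $\gamma_{P\ell}$ on this subgrid. By \eqref{eq:link}, the terms of $a^*$ are forced to encode the same labelings as the true slope vector.

By quantifier elimination for algebraically closed fields, legibility and encoding are quantifier-free conditions of bounded size. Thus $a^*$ is legible over $\overline{\F_q}$. Its unique labeling $u^*$ is Galois invariant, and so has entries in $\F_q$. It is then forced that $a^*$ is legible and encodes both $u^*$ and the true labeling. Hence every position of the subgrid is readable, a contradiction.
\end{proof}

Let $\Lambda$ be the number of readable positions of vertices in $S^+$. By (M1), their tuples in $\F_q^s$ are distinct and obey $\cR$, because any violation would transfer to a realization. Hence
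\[
\Lambda\le\min\{h(q),\,Q^2+Q+1\}.
\]
We may assume that $\eta$ is small. Then Claim~\ref{clm:readable} gives $\Lambda\gtrsim Q^2$, and clearly $|S^+|\gtrsim n$. Apply \eqref{eq:variance}, or its dual, twice. All but $\lesssim Q$ positions $w$ are incident with at most $(1+\eta)\Lambda/Q$ of these readable positions, and with the positions of at most $(1+\eta)|S^+|/Q$ vertices of $S^+$. The exceptional clusters $B_w$ carry $o(e_S)$ edges. Claims~\ref{clm:crowded} and~\ref{clm:readable} now show that $\bar d:=e_S/|S|$ satisfies
\[
\bar d\le(1+O(\eta))\frac{\Lambda}{Q}\qquad\text{and}\qquad\bar d\le(1+O(\eta))\frac{|S^+|}{Qq}.
\]
Squaring the first bound, and multiplying the two bounds, we obtain
\[
\bar d^{\,2}\le(1+O(\eta))\min\{h(q),\,|S^+|/q\}.
\]
Write $|S^+|=xh(x)$. Whether $q\le x$ or $q>x$, the minimum is at most $h(x)=\varphi(|S^+|)^2$. Finally, some $v\in S$ has degree at most $\bar d$, and $|S^+|\le n_v$. Rescaling $\eta$ proves the proposition.
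\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}(i)]
We use the Erd\H{o}s--Simonovits regularization lemma in the form of~\cite[Proposition 2.7]{JS}. It states that, for $n\ge n_0(\alpha)$ and $A\ge1$, an $n$-vertex graph with at least $An^\alpha$ edges has a subgraph with $m\ge n^{\Omega_\alpha(1)}$ vertices and at least $\frac25Am^\alpha$ edges, whose degrees differ by a factor $O_\alpha(1)$. Apply it to a largest bipartite subgraph of an extremal graph. Proposition~\ref{prop:local}, with $G=G'$, and \eqref{eq:alpha} then give
\begin{equation}\label{eq:rough}
\ex(n,\cF)=O(n\varphi(n)).
\end{equation}

Now fix $\eta>0$, and let $G$ be any $\cF$-free graph on $n$ vertices. A set of $\delta n$ vertices meets $O(\delta^{\alpha-1})n\varphi(n)$ edges. Indeed, we may split the other vertices into sets of that size and apply \eqref{eq:rough}. So, for large $C$, deleting all vertices of degree above $C\varphi(n)$ loses at most $\eta n\varphi(n)$ edges. Next, repeatedly delete vertices of degree below $\eta\varphi(n)$. We keep the name $G$ for what remains.

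Call $v$ \emph{bad} if $d_G(v)>(1+\eta)\varphi(n_v)$. At most $\eta n\varphi(n)$ edges meet bad vertices. Otherwise, a random bipartition gives a bipartite subgraph of minimum degree at least $\eta\varphi(n)/4$ with one side entirely bad, contrary to Proposition~\ref{prop:local}.

Every edge $xy$ has $n_x+n_y\le n$, since $G$ has no short odd cycle. By \eqref{eq:alpha} and the convexity of $t^{1-\alpha}$, an edge with no bad end satisfies
\[
\frac1{d_G(x)}+\frac1{d_G(y)}\ge\frac{2-o(1)}{(1+\eta)\varphi(n/2)}.
\]
The left side sums to at most $n$ over all edges. Hence the original graph has at most $(1+O(\eta))\frac n2\varphi(\frac n2)$ edges. Let $\eta\to0$.
\end{proof}

\section{Designing rules with sharp bounds}\label{sec:rules}

In this section, we construct one rule for each part of Theorem~\ref{thm:main}. Their dimensions must be bounded, because $\eps$ depends on $s$.

If $p\equiv1\pmod t$ is prime and $\zeta\in\F_p$ has order $t$, then Hilbert's Theorem 90 gives a nonzero $\omega\in\F_{p^t}$ with $\omega^p=\zeta\omega$. This element generates $\F_{p^t}$, and $\omega^t\in\F_p$.

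\begin{lemma}\label{lem:rational}
For integers $0<u<t$, there is a rule of dimension $3$ with $\nu(q)\le q^{1-u/t}$ for all $q$. Equality holds when $q$ is a power of $p^t$ and $p\equiv1\pmod t$.
\end{lemma}

\begin{proof}
Names are triples $(\omega,\zeta,y)$. We require all names to have the same $\omega$ and $\zeta$. If $Y$ is the set of last entries, we also require the map
\[
(y_j)_{0\le j<t}\longmapsto\Bigl(\sum_jy_j(\zeta^i\omega)^j\Bigr)_{0\le i<t-u}
\]
to be injective on $Y^t$. Then $|Y|^t\le q^{t-u}$.

For equality, take $\omega,\zeta$ as above. The map is $\F_{p^t}$-linear, so by taking direct sums we may assume that $q=p^t$. Let $Y$ be the $\F_p$-span of $1,\omega,\dots,\omega^{t-u-1}$. Suppose that the vector with entries $y_j=\sum_lc_{jl}\omega^l\in Y$ is in the kernel, and put $z_l:=\sum_jc_{jl}\omega^j$. The $i$th equation is $\sum_l\omega^lz_l^{p^i}=0$, which is equivalent to $\sum_l(\zeta^{-i}\omega)^lz_l=0$. This is a Vandermonde system. So all $z_l$ vanish, and hence so do all $c_{jl}$.
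\end{proof}

For the irrational case, we force a recurrence among the Jordan blocks of an operator. Irrational dimensions forced by finitely many operator relations also occur in work on the Atiyah problem; see Grabowski~\cite{Grabowski}. Put
\[
\theta:=\frac{3-\sqrt5}2,\qquad f_0:=0,\quad f_1:=1,\quad f_{j+1}:=3f_j-f_{j-1}.
\]
Then $\theta^2-3\theta+1=0$ and $\theta f_j-f_{j-1}=\theta^j$.

Let $H$ be a finite abelian group, and put $V:=H^2$. We call a pair of sets $\Delta\subseteq V^{12}$ and $\Delta'\subseteq H$ \emph{admissible} if $\Delta+\Delta+\Delta$ is the graph of a partial function
\[
v\longmapsto\bigl(Tv,Rv,(\Phi_iv,\Psi_iv,\Omega_iv)_{i=1,2,3}\bigr),
\]
and the following hold whenever their terms are defined.
\begin{enumerate}[(A1)]
\item $T\Phi_iv=\Phi_iTv$, $T\Psi_iv=\Psi_iTv$ and $T\Omega_iv=\Psi_iv$.
\item If $Tv=0$, then $v\in H\times\{0\}$ and $\Phi_iv=0$.
\item If $Tw_i=z_i$ and $Tz_i=0$ for $i=1,2,3$, and $\sum\Phi_iw_i=\sum\Psi_iz_i=0$, then all $z_i=0$.
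\item If $v\in\Delta'\times\{0\}$, then $Tv=0$ and $TRv=v$.
\end{enumerate}

\begin{lemma}\label{lem:golden}
There is an absolute constant $c_1$ for which the following statements hold.
\begin{enumerate}[(a)]
\item Let $(\Delta,\Delta')$ be admissible. If $\cA-\cA\subseteq\Delta$, $Y-Y\subseteq\Delta'$ and $|\cA|=|V|/K>0$, then $K\ge1$ and $|Y|\le K^{c_1}|H|^\theta$.
\item For $H=\F_p^{f_j}$, there is an admissible pair of subspaces with dimensions $2f_j$ and $f_{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $\cA$ projects injectively onto a set $A\subseteq V$ of first entries, so $K\ge1$. The operators are defined on $A-A$ and respect signed sums of up to three of its elements. Call $v_0,\dots,v_m\in A-A$ an \emph{$m$-chain} if $Tv_0=0$ and $Tv_l=v_{l-1}$ for $l\ge1$. Let $B_m$ be the set of entries $v_0$ of $m$-chains. By (A2), we have $1\le|B_m|\le|H|$. We claim that
\begin{equation}\label{eq:recurrence}
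|B_{m+1}|^3\le K^{O(m+1)}|B_m||B_{m+2}|.
\end{equation}

For each triple in $B_{m+1}^3$, fix three corresponding chains $(v^i_l)_{l\le m+1}$. List all the vectors $v_l^i$, $\Phi_iv_l^i$, $\Psi_iv_l^i$ and $\Omega_iv_l^i$, together with
\[
x_l:=\sum_i\Phi_iv_l^i,\qquad y_l:=\sum_i\Psi_iv_l^i\quad(l\le m+1),\qquad y_{m+2}:=\sum_i\Omega_iv_{m+1}^i.
\]
Choose a random translate of $A$ for each place in the list. For some choice, a proportion at least $K^{-O(m+1)}$ of the lists lie in these translates. Keep those lists, and subtract one of them from all of them. All entries now lie in $A-A$. The chain equations and the displayed formulas still hold, by additivity. By (A1) and (A2), the sequences $x_1,\dots,x_{m+1}$ and $y_0,\dots,y_{m+2}$ are chains. Hence $(x_1,y_0)\in B_m\times B_{m+2}$. Applying (A3) to the difference of two lists shows that this pair determines the triple. This proves \eqref{eq:recurrence}.

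Take logarithms in \eqref{eq:recurrence}, multiply by $\theta^{m+1}$, and sum over $m\ge0$. The terms $\log|B_m|$ with $m\ge2$ cancel. What remains is $|B_1|\le K^{O(1)}|B_0|^\theta$.

Finally, keep at least $|Y|/K$ elements $y\in Y$ for which $(y,0)$ lies in one translate of $A$, and fix one of them, $y_0$. Among these, keep at least $|Y|/K^2$ for which $R(y-y_0,0)$ lies in one translate of $A$, and fix one of them, $y_1$. By (A4), each remaining $y$ has $(y-y_1,0)\in B_1$. So $|Y|\le K^2|B_1|$.

(b) Put $n_l:=f_{j+1-l}$ for $1\le l\le j$, and $n_l:=0$ for $l>j$. Then $\sum n_l\le2f_j=\dim V$. Let $T$ have exactly $n_l$ nilpotent Jordan blocks of length at least $l$, and let it be the identity on a complement. Choose coordinates with $\ker T=H\times\{0\}$.

For all $l\ge2$, we have $3n_l\le n_{l-1}+n_{l+1}$. Consider the pairs $(i,B)$, where $i\in[3]$ and $B$ is a block of length $l\ge2$. Working from the longest blocks down, we can assign to them distinct targets in two copies of the set of blocks. The target has length at least $l-1$ if it is in the first copy, and at least $l+1$ if it is in the second.

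In the first case, let $\Phi_i$ map $B$ onto the $T$-submodule of length $l-1$ of its target. In the second, let $\Psi_i$ map $B$ onto the $T$-submodule of length $l$. Choose these maps to commute with $T$, and let $\Phi_i,\Psi_i$ vanish on all other summands. The image of $\Psi_i$ lies in $TV$. Choose a linear $R$ with $TR$ equal to the identity on $TV$, and put $\Omega_i:=R\Psi_i$.

Let $\Delta$ be the graph of these operators, and define $\Delta'$ by $\Delta'\times\{0\}=\ker T\cap TV$. Conditions (A1), (A2) and (A4) are immediate. In (A3), the component of $z_i$ in $B$ is recorded in the target of $(i,B)$. The targets are distinct, so (A3) holds too.
\end{proof}

\begin{lemma}\label{lem:irrational}
Let $t\ge c_1$ be a positive integer, and put $\kappa:=25-22/t-(1-\theta)/t^2$. There is a rule of dimension $26$ with $\nu(q)\le q^\kappa$ for all $q$. Moreover, $\nu(q)\ge p^{-\theta^j}q^\kappa$ when $q=p^{t^2f_j}$ and $p\equiv1\pmod{t^2}$.
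\end{lemma}

\begin{proof}
Names are triples $(\omega,e,y)\in\F_q\times\F_q^{24}\times\F_q$. We require all names to have the same $\omega\ne0$. Let $E$ and $Y$ be the sets of entries $e$ and $y$. We also require
\[
\Delta:=\bigcap_{0\le i<t}\omega^i(E-E)\qquad\text{and}\qquad\Delta':=\bigcap_{0\le i<t^2}\omega^i(Y-Y)
\]
to be admissible for $H=\F_q$. A failure is witnessed by boundedly many names, so this is a rule.

By averaging, suitable translates of the sets $\omega^iE$ have an intersection $\cA$ of density at least $(|E|/q^{24})^t$. Likewise, suitable translates of the sets $\omega^iY$ have an intersection of density at least $(|Y|/q)^{t^2}$. Write $|\cA|=q^2/K$. Lemma~\ref{lem:golden}(a) gives $K\ge1$ and
\[
|E|\le K^{-1/t}q^{24-22/t},\qquad|Y|\le K^{c_1/t^2}q^{1-(1-\theta)/t^2}.
\]
Since $t\ge c_1$, we obtain $|E||Y|\le q^\kappa$.

For the construction, let $\omega$ generate $\F_{p^{t^2}}$ with $\omega^{t^2}\in\F_p$. Write $\F_q=\bigoplus_{0\le i<t^2}\omega^iH_0$, where $H_0\cong\F_p^{f_j}$. Let $(\Delta_0,\Delta_0')$ be the pair for $H_0$ from Lemma~\ref{lem:golden}(b). Let $E$ consist of the vectors whose $i$th component lies in $\Delta_0$ whenever $t\mid i$. Let $Y$ consist of the elements whose component of index $0$ lies in $\Delta_0'$. Then $(\Delta,\Delta')$ is a direct sum of copies of $(\Delta_0,\Delta_0')$, and so is admissible. Finally,
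\[
|E||Y|=q^{25-22/t}p^{f_{j-1}-f_j}=p^{-\theta^j}q^\kappa.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:log}
For every prime $p$, there is a rule of dimension $2$ with $\nu(q)=\log_pq$ when $q$ is a power of $p$, and $\nu(q)=0$ otherwise.
\end{lemma}

\begin{proof}
Forbid all names if $p\ne0$ in the field. Recall that $\operatorname{Tr}(w)=0$ exactly when $w=z^p-z$ for some $z$. We may therefore forbid $\operatorname{Tr}(xy)=0$ for a name $(x,y)$. For distinct names $(x,y)$ and $(x',y')$, we also forbid $\operatorname{Tr}(xy'-cxy)=0$ for $c=1,\dots,p-1$. Together these conditions say that the matrix $(\operatorname{Tr}(xy'))$ is diagonal and nonsingular. So the entries $x$ are linearly independent over $\F_p$. A pair of dual bases attains the resulting bound.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:transfer} with $s=2k+4$. Let $I$ be the image of $(2k-\eps,2k)$ under the map $\sigma\mapsto\alpha$ in \eqref{eq:alpha}. Imposing rules on disjoint sets of coordinates multiplies their functions $\nu$. An unrestricted coordinate contributes a factor $q$. We require unused coordinates to be zero. Since the forbidden graphs are connected, we may add isolated vertices to any construction.

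For (i), write $\sigma=2k-u/t$. Combine Lemma~\ref{lem:rational} with $2k-1$ unrestricted coordinates. Then $\nu(q)\le q^\sigma$, with equality at $q=p^t$ for primes $p\equiv1\pmod t$. The ratio of consecutive such $q$ tends to $1$. So the two parts of Theorem~\ref{thm:transfer} give $\ex(n,\cF)\sim(n/2)^\alpha$.

For (ii), combine Lemmas~\ref{lem:rational} and~\ref{lem:irrational}, for the same $t$, with $2k-26$ unrestricted coordinates. This gives $\nu(q)\le q^\sigma$, where
\[
\sigma=2k-\frac{u+22}t-\frac{1-\theta}{t^2}.
\]
These numbers are irrational, and those in $(2k-\eps,2k)$ are dense there. It remains to find, for every large $x$, a prime power $q\sim x$ of large characteristic with $\nu(q)\sim q^\sigma$.

Choose $j$ with $f_j=\Theta((\log x)^{2/3})$, and put $P:=x^{1/(t^2f_j)}$. Then $f_j=\Theta((\log P)^2)$. The prime number theorem for arithmetic progressions, with its classical error term, gives a prime $p\equiv1\pmod{t^2}$ with $p=P(1+O((\log P)^{-3}))$. Hence $q:=p^{t^2f_j}\sim x$. Also $p^{\theta^j}\to1$, because $\theta^j=O(1/f_j)$. Thus $\nu(q)\sim q^\sigma$, as required.

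For (iii), add to the rule from (i) the rule of Lemma~\ref{lem:log}, for a fixed prime $p\ge p_0$ with $p\equiv1\pmod t$. Then $\nu(q)\le q^\sigma\log_pq$, with equality at all powers of $p^t$. These form a geometric progression, so $\ex(n,\cF)=\Theta(n\varphi(n))$. Now use \eqref{eq:alpha}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:single}]
Let $F_1,\dots,F_m$ be the bipartite members of a family from (ii). Passing to a bipartite subgraph shows that $\ex(n,\{F_1,\dots,F_m\})=\Theta(n^\alpha)$. In particular, each $F_i$ contains a cycle. Let $F$ be the join $F_1\vee\dots\vee F_m$, and put $r:=\chi(F)-1=2m-1$.

Simonovits's decomposition theorem (see~\cite[Section 2]{FS}) states that $\ex(n,F)\le t_r(n)+O(\ex(n,\mathcal M)+n)$. Here $\mathcal M$ consists of the graphs that create $F$ when placed inside one part of a large complete $r$-partite graph. Every $F_i$ lies in $\mathcal M$, which proves the upper bound.

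For the lower bound, place an extremal $\cF$-free graph inside one part $W$ of the $r$-partite Tur\'an graph. Suppose that this creates a copy of $F$. Each other part meets at most one factor $F_i$. Since the graph on $W$ is $C_4$-free, at least $m-1$ factors have at most one vertex in $W$. Each of them has an edge outside $W$, and so meets two other parts. These factors use all $2m-2$ other parts. The last factor therefore lies in $W$, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:end}

We have shown that an asymptotic formula for a Tur\'an number does not force its exponent to be rational, and that every rational number in an interval occurs in such a formula. Our interval is short and lies close to $3/2$, because Lemma~\ref{lem:field} needs a graph almost as dense as a projective plane. We do not settle Question~\ref{q:ES}(a) outside this range.

Our forbidden families are large. Their nonbipartite members are needed only for the leading coefficient, but the proof uses several bipartite obstructions in an essential way. The join in Corollary~\ref{cor:single} combines them only by raising the chromatic number. We leave the following problem open.

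\begin{ques}
Is there a single bipartite graph $F$ with $\ex(n,F)=\Theta(n^\alpha)$ for an irrational $\alpha$?
\end{ques}

\begin{thebibliography}{99}
\bibitem{BKT} J. Bourgain, N. Katz and T. Tao. A sum-product estimate in finite fields, and applications. \emph{Geom. Funct. Anal.} 14 (2004), 27--57.
\bibitem{Brown} W. G. Brown. On graphs that do not contain a Thomsen graph. \emph{Canad. Math. Bull.} 9 (1966), 281--285.
\bibitem{BC} B. Bukh and D. Conlon. Rational exponents in extremal graph theory. \emph{J. Eur. Math. Soc.} 20 (2018), 1747--1757.
\bibitem{Conlon} D. Conlon, O. Janzer, T. Jiang, J. Kim, J. Lee, H. Liu, S. Longbrake and L. Yepremyan. A proof of the rational exponents conjecture. arXiv:2610.18713.
\bibitem{Elekes} G. Elekes. On linear combinatorics I. \emph{Combinatorica} 17 (1997), 447--458.
\bibitem{Erdos} P. Erd\H{o}s. On the combinatorial problems which I would most like to see solved. \emph{Combinatorica} 1 (1981), 25--42.
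\bibitem{ERS} P. Erd\H{o}s, A. R\'enyi and V. T. S\'os. On a problem of graph theory. \emph{Studia Sci. Math. Hungar.} 1 (1966), 215--235.
\bibitem{ES} P. Erd\H{o}s and M. Simonovits. Compactness results in extremal graph theory. \emph{Combinatorica} 2 (1982), 275--288.
\bibitem{Fur1} Z. F\"uredi. New asymptotics for bipartite Tur\'an numbers. \emph{J. Combin. Theory Ser. A} 75 (1996), 141--144.
\bibitem{Fur2} Z. F\"uredi. An upper bound on Zarankiewicz' problem. \emph{Combin. Probab. Comput.} 5 (1996), 29--33.
\bibitem{FS} Z. F\"uredi and M. Simonovits. The history of degenerate (bipartite) extremal graph problems. In \emph{Erd\H{o}s Centennial}, Bolyai Soc. Math. Stud. 25 (2013), 169--264.
\bibitem{Grabowski} \L. Grabowski. On Turing dynamical systems and the Atiyah problem. \emph{Invent. Math.} 198 (2014), 27--69.
\bibitem{HY} J. Hou and C. Yang. On the generalized rational exponents conjecture. arXiv:2608.19923.
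\bibitem{HLW} J. Hu, Z. Liu and C. Wu. Universality of rational exponents in generalized Tur\'an problems. arXiv:2612.32106.
\bibitem{JS} T. Jiang and R. Seiver. Tur\'an numbers of subdivided graphs. \emph{SIAM J. Discrete Math.} 26 (2012), 1238--1255.
\bibitem{KWZ} L. Kang, Y. Wang and X. Zhao. Bipartite Tur\'an numbers without asymptotic leading coefficients. arXiv:2612.24129.
\bibitem{KSV} P. Keevash, B. Sudakov and J. Verstra\"ete. On a conjecture of Erd\H{o}s and Simonovits: even cycles. \emph{Combinatorica} 33 (2013), 699--732.
\bibitem{Tao} T. Tao. Product set estimates for non-commutative groups. \emph{Combinatorica} 28 (2008), 547--594.
\bibitem{TV} T. Tao and V. Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.
\bibitem{Watkins} M. E. Watkins. Connectivity of transitive graphs. \emph{J. Combin. Theory} 8 (1970), 23--29.
\end{thebibliography}

\end{document}
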